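# Exact counting forces stability in finitely homogeneous structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a homogeneous structure in a finite relational language is stable if it carries a Harman–Snowden measure with positive values in an ordered field. This settles the conjecture of Anscombe, Macpherson, Steinhorn and Wolf that such a structure is a limit of a multidimensional exact class if and only if it is stable. We deduce that, in every finite relational language, all sufficiently regular finite structures are homogeneous. We also obtain the Cherlin–Lachlan rank bound for finite homogeneous structures without the classification of finite simple groups.

## 1. Introduction

Throughout, $L$ is a finite relational language. A structure is *homogeneous* if every isomorphism between finite substructures extends to an automorphism.

Harman and Snowden [HS] introduced measures on oligomorphic groups. Such a measure allows one to integrate over infinite sets and to do finite-dimensional linear algebra with invariant matrices indexed by them. They use this to construct tensor categories. We use it to study finite structures.

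### Previous results

**Exact classes.** A class $\mathcal C$ of finite structures is a *multidimensional exact class* (m.e.c.) if every formula $\varphi(\bar x,\bar y)$ has the following property. There are finitely many parameter-free formulas $\theta_j(\bar y)$, partitioning the parameter tuples in each $A\in\mathcal C$, such that $|\varphi(A,\bar b)|$ depends only on $A$ and on the $\theta_j$ satisfied by $\bar b$.

Anscombe, Macpherson, Steinhorn and Wolf conjectured that *a homogeneous $L$-structure is elementarily equivalent to an ultraproduct of an m.e.c. if and only if it is stable* [AMSW, §4.1, part (i) of the conjecture]. They note that "if" follows from work of Lachlan and of Wolf [Wo]. They prove "only if" for graphs, using the Lachlan–Woodrow classification, and for some further cases, including tournaments and the generic bipartite graph [AMSW, Theorem 4.1.6].

**Regularity.** Call a finite $L$-structure $A$ *$k$-regular* if, for every quantifier-free $\varphi(x,\bar y)$ with $|\bar y|\le k$, the number $|\varphi(A,\bar b)|$ depends only on the quantifier-free type of $\bar b$. For graphs this is $k$-tuple regularity. Cameron [Ca], and independently Gol'fand, proved that 5-tuple regular graphs are homogeneous. Heinrich, Schneider and Schweitzer [HSS] extended this to vertex-coloured graphs. These proofs proceed by explicit classification.

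**The rank bound.** Lachlan's theory of finite homogeneous $L$-structures rests on a bound, depending only on $L$, for their stability-theoretic rank. Lachlan and Shelah [LS] proved it for binary languages. Cherlin and Lachlan [CL] proved it in general using the classification of finite simple groups (CFSG).

### New results

Positive measures are defined in §2.

**Theorem A.** *For a countably infinite homogeneous $L$-structure $M$, the following are equivalent.*

1. *$M$ is stable.*
2. *$M$ is elementarily equivalent to an ultraproduct of an m.e.c.*
3. *$M$ carries a positive measure with values in some ordered field.*

The new implication is (3)⇒(1). It proves the conjecture for every finite relational language.

**Theorem B.** *For every $L$ there is $k$ such that every finite $k$-regular $L$-structure is homogeneous.*

Neither (3)⇒(1) nor Theorem B uses CFSG or any classification of homogeneous structures. We therefore also obtain a CFSG-free proof of the following known statement. By the standard relation between the order property and Shelah's 2-rank, it gives the rank bound for finite structures.

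**Corollary C.** *For every quantifier-free $L$-formula $\varphi(\bar x,\bar y)$ there is $n$ such that no finite homogeneous $L$-structure contains tuples $\bar a_i,\bar b_j$ $(i,j\le n)$ with $\varphi(\bar a_i,\bar b_j)\Leftrightarrow i\le j$.*

The hypotheses of Theorem A are needed.

- Without positivity, $(\mathbb Q,<)$ and the Rado graph have measures [HS, BN].
- With approximate counting, the Rado graph is a limit of Paley graphs.
- Without the condition on the language, symplectic spaces over $\mathbb F_2$ give an unstable example with exact counting.

We do not treat structures that are merely interpretable in an ultraproduct of an m.e.c., and we give no explicit $k$ in Theorem B.

### Method and credits

We first find definable sets of essentially minimal size (§4). A removal lemma shows that they carry no nontrivial dependence, and a moment computation then shows that they have no infinite, coinfinite definable subset (§5). We globalise in §6.

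The integration and matrix calculus come from [HS]. We also adapt the following ideas:

- the absolute bound [DGS];
- eigenvalue bounds from multiplicities [Go];
- coarse dimension [Hr];
- infinitary hypergraph removal [Ta, Au], applied to measured structures in [Ev];
- the cylinder-intersection argument of [BNS];
- Lachlan's normalisation lemma [La1];
- finiteness of the number of types of indiscernible sequences, as exploited in [BFM].

## 2. Positive measures

Until §7, $M$ is a countably infinite homogeneous $L$-structure, $G=\operatorname{Aut}(M)$, and $r\ge2$ bounds the arities in $L$. Thus $M$ is $\omega$-categorical and $\omega$-saturated, and it has quantifier elimination. Subscripts on groups denote stabilisers, which are pointwise for finite parameter sets.

"Definable" means definable with parameters in $M^{\rm eq}$. Equivalently, a definable set is a subset of a sort that is invariant under an open subgroup of $G$. It is *real* if it lies in some $M^n$. If $V\le U$ are open subgroups, then $U/V$ is a definable set. Only finitely many subgroups lie between $V$ and $U$, since each is a union of double cosets of $V$.

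**Definition 2.1.** Let $R$ be an ordered field. A *positive measure* assigns to each real definable set $X$ an element $\mu(X)\in R$ such that:

- singletons have measure $1$, and nonempty sets have positive measure;
- $\mu$ is finitely additive and $G$-invariant;
- if all fibres of a definable map $X\to Y$ have measure $c$, then $\mu(X)=c\,\mu(Y)$.

This is a measure in the sense of [HS, §3], relative to the stabiliser class generated by $M$, with positivity added. Fix such a $\mu$ until §7. We may assume that $R$ is real closed.

A function $X\to R$ is *definable* if it has finitely many values and definable level sets. Its integral is the evident finite sum. By invariance, integrating out a variable gives a definable function. The axioms then give Fubini's theorem.

The measure extends to all definable sets. Given a definable surjection $\pi:D\to Y$ with $D$ real, put $m(y)=\mu(\pi^{-1}y)$ and
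$$\int_Y f=\int_D (f/m)\circ\pi .$$
For a second cover $D'$, both candidates equal the integral of $f/(mm')$ over $D\times_YD'$, so this is well defined. Product covers give Fubini's theorem on products, and applying it to graphs of maps gives the last axiom.

Write $\mathbb E_X=\mu(X)^{-1}\int_X$. Positivity gives the Cauchy–Schwarz inequality and shows that definable surjections do not increase measure. Infinite sets have *infinite* measure, meaning measure larger than every integer.

As in [HS, §7], a *matrix* is a definable function on a product $X\times Y$. Products and traces are defined by integration, and $\operatorname{tr}(AB)=\operatorname{tr}(BA)$. If an open subgroup $U$ preserves $X$, the $U$-invariant $X\times X$ matrices form a finite-dimensional algebra. The form $\langle A,B\rangle=\operatorname{tr}(A^tB)$ on it is positive definite.

**Lemma 2.2 (absolute bound).** *Let $P$ be an idempotent matrix on $X$. Let $(v_a)_{a\in A}$ be a definable family of distinct functions on $X$ with $Pv_a=v_a$. Then $\operatorname{tr}P\ge0$, and $\mu(A)\le(\operatorname{tr}P+2)^s$ for some $s\in\mathbb N$.*

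*Proof.* Let $J$ be any idempotent in an invariant matrix algebra $\mathcal A$, and let $Q$ be the orthogonal projection of $I$ onto $J\mathcal A$. Since $I-Q$ is orthogonal to $Q\mathcal A$, we have $Q^t=Q^tQ$. Hence $Q$ is a symmetric idempotent, and
$$\operatorname{tr}J=\langle I,J\rangle=\langle Q,J\rangle=\operatorname{tr}(JQ)=\operatorname{tr}Q=\langle Q,Q\rangle\ge0 .$$

Let $\rho_1,\dots,\rho_s$ be the nonzero values of $\rho(a,b)=\int(v_a-v_b)^2$. Then
$$I_A(a,b)=\prod_{j=1}^s\bigl(1-\rho(a,b)/\rho_j\bigr).$$
Each factor is a function of $a$, plus a function of $b$, plus a multiple of $\int v_a\,Pv_b$. It therefore factors, as a matrix, through $P\oplus I_2$.

It follows that $I_A=FWH$ for some matrices $F,H$, where $W=(P\oplus I_2)^{\otimes s}$. The matrix $J=WHFW$ is an idempotent of trace $\mu(A)$, and $W-J$ is also idempotent. Thus $\mu(A)\le\operatorname{tr}W$. ∎

Given an infinite $N\in R$, put
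$$\delta(u)=\inf\{q\in\mathbb Q:u\le N^q\}\quad(u>0),\qquad \delta(X)=\delta(\mu(X)).$$
We have $\delta(uv)=\delta(u)+\delta(v)$ when both terms are finite. Call $u$ *moderate* if $|u|\le N^q$ for every rational $q>0$. Call it *negligible* if $|u|\le N^{-q}$ for some rational $q>0$. A moderate multiple of a negligible element is negligible.

**Lemma 2.3 (mixing).** *Let $X,Y$ be orbits of an open subgroup $U$. Suppose that every $U$-equivariant quotient of $X$ with more than one point has $\delta>0$. Let $h:X\times Y\to R$ be $U$-invariant, with moderate values, and suppose $\mathbb E_xh(x,y)=0$ for all $y$. Then there is a rational $\varepsilon>0$ such that*
$$|\mathbb E_{x,y}\,h(x,y)\alpha(x)\beta(y)|\le N^{-\varepsilon}\max|\alpha|\max|\beta|$$
*for all definable functions $\alpha,\beta$.*

*Proof.* Put $S(x,x')=\mu(X)^{-1}\mathbb E_y\,h(x,y)h(x',y)$. This matrix is symmetric and positive semidefinite, and $\operatorname{tr}S=\mathbb Eh^2$ is moderate.

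In the finite-dimensional algebra $R[S]$, a sum of squares vanishes only if every term does, as one sees by taking traces. So $R[S]$ is a product of copies of $R$. Hence $S=\sum\lambda_iP_i$, where the $P_i$ are nonzero orthogonal symmetric idempotents with sum $I$, and $\lambda_i\ge0$.

Suppose $\lambda_i\ne0$. Since $S$ kills constants, so does $P_i$. A nonzero symmetric matrix that kills constants cannot have all its columns equal. The distinct columns of $P_i$ thus form a quotient of $X$ with $\delta>0$, and Lemma 2.2 gives $\delta(\operatorname{tr}P_i)>0$. Since $\lambda_i\operatorname{tr}P_i\le\operatorname{tr}S$, the eigenvalue $\lambda_i$ is negligible.

Finally,
$$\mathbb E_y\bigl(\mathbb E_x h(x,y)\alpha(x)\bigr)^2=\mathbb E[\alpha\cdot S\alpha]\le(\max_i\lambda_i)\,\mathbb E\alpha^2 .$$
The lemma follows by Cauchy–Schwarz. ∎

## 3. A removal lemma

The next lemma says that a distribution whose $r$-dimensional marginals are nearly uniform cannot be supported on a null set.

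**Lemma 3.1.** *Let $Y$ be an orbit of an open subgroup, let $n\ge r$, and let $f:Y^n\to R$ be definable and nonnegative. Suppose that $\mathbb E[fg]-\mathbb E[g]$ is infinitesimal for every definable $g$ with $0\le g\le1$ that depends on at most $r$ coordinates. Then $\mu(\operatorname{supp}f)/\mu(Y)^n$ is not infinitesimal.*

*Proof.* The set $Y$ is an equivariant image of a real orbit, with fibres of constant measure. Pulling back $f$, and averaging test functions over fibres, we may assume that $Y$ is real.

Let $\operatorname{st}$ denote the real standard part. The formulas
$$m(D)=\operatorname{st}\mathbb E[1_D],\qquad \nu(D)=\operatorname{st}\mathbb E[f1_D]$$
define Borel probability measures on the Stone space of the definable subsets of $Y^n$. For $e\subseteq[n]$, let $\mathcal B_e$ be the $\sigma$-algebra generated by the definable sets depending only on coordinates in $e$. Put
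$$\mathcal B_{e,s}=\bigvee_{e'\subseteq e,\ |e'|\le s}\mathcal B_{e'} .$$
Below, $F$ ranges over the $r$-subsets of $[n]$. By hypothesis $m=\nu$ on each $\mathcal B_F$. Conditional expectations and orthogonality refer to $m$.

*Relative independence.* For bounded $\mathcal B_e$-measurable $h$ and any $e_1,\dots,e_j\subseteq[n]$, we claim that
$$E\Bigl(h\Bigm|\bigvee_i\mathcal B_{e_i}\Bigr)=E\Bigl(h\Bigm|\bigvee_i\mathcal B_{e\cap e_i}\Bigr).\tag{3.1}$$
After subtracting the right side from $h$, we may assume that it is zero. Approximate $h$ within $\eta$ in $L^1$ by a rational-valued definable function $h'$ of the coordinates in $e$.

Let $D=\bigcap D_i$, where $D_i$ is definable and depends only on $e_i$. Fixing the coordinates outside $e$ turns $D$ into a set $D'\in\bigvee_i\mathcal B_{e\cap e_i}$. So $|\int h'1_{D'}\,dm|\le\eta$. Fubini's theorem for $\mu$ gives $|\int h'1_D\,dm|\le\eta$. Letting $\eta\to0$ gives $\int h1_D\,dm=0$, which proves (3.1).

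*Removal.* We prove by induction on $s\le r$:

> $(\mathrm R_s)$ If $A_F\in\mathcal B_{F,s}$ and $m(\bigcap_FA_F)=0$, then $\nu(\bigcap_FA_F)=0$.

The case $s=0$ is trivial, so let $s\ge1$. For $|e|=s$ and bounded $\mathcal B_e$-measurable $g$, write $g^\flat=E(g\mid\mathcal B_{e,s-1})$. By (3.1), we may replace $g$ by $g^\flat$ when integrating against a function measurable with respect to the join of the $\mathcal B_{e'}$ with $|e'|\le s$ and $e'\ne e$.

For $|e|=s$, choose finite algebras $\mathcal B_e^t$ that increase with $t$ and generate $\mathcal B_e$. For $I\subseteq[n]$ put
$$\mathcal G_I^t=\mathcal B_{I,s-1}\vee\bigvee_{e\subseteq I,\ |e|=s}\mathcal B_e^t .$$
Then
$$E(1_{A_F}\mid\mathcal G^t_{[n]})=E(1_{A_F}\mid\mathcal G^t_F).\tag{3.2}$$
To see this, put $h=1_{A_F}-E(1_{A_F}\mid\mathcal G_F^t)$. Integrate $h$ against a bounded product $u\prod_{|e|=s}g_e$, where $u$ is $\mathcal B_{[n],s-1}$-measurable and $g_e$ is $\mathcal B_e^t$-measurable. For each $e\not\subseteq F$, replace $g_e$ by $g_e^\flat$ and absorb it into $u$. The remaining function $h\prod_{e\subseteq F}g_e$ is $\mathcal B_F$-measurable and orthogonal to $\mathcal B_{F,s-1}$. By (3.1) it is orthogonal to $u$, proving (3.2).

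Let $K=\binom nr$, and put
$$A_F^t=\bigl\{E(1_{A_F}\mid\mathcal G_F^t)>1-\tfrac1{2K}\bigr\},\qquad A^t=\bigcap_FA_F^t .$$
By (3.2), $m(A^t\setminus A_F)\le m(A^t)/(2K)$. Summing over $F$ gives $m(A^t)\le m(A^t)/2$, so $m(A^t)=0$. By martingale convergence,
$$\nu(A_F\triangle A_F^t)=m(A_F\triangle A_F^t)\to0 .$$
It therefore suffices to show that $\nu(A^t)=0$.

Let $D=\bigcap_{|e|=s}D_e$, where $D_e$ is an atom of $\mathcal B_e^t$. On $D$, each $A_F^t$ agrees with some $A_F'\in\mathcal B_{F,s-1}$. With $A'=\bigcap A_F'$ we have
$$0=m(D\cap A')=\int1_{A'}\prod_e1_{D_e}^\flat\,dm .$$
So $A'\cap\bigcap_e\{1_{D_e}^\flat>0\}$ is $m$-null. By $(\mathrm R_{s-1})$ it is $\nu$-null. Each set $D_e\setminus\{1_{D_e}^\flat>0\}$ is an $m$-null member of $\mathcal B_e$, and so is also $\nu$-null. Hence $\nu(D\cap A^t)=0$. Summing over the finitely many $D$ proves $(\mathrm R_s)$.

*Conclusion.* By quantifier elimination, $\operatorname{supp}f$ is a finite union of sets $\bigcap_FA_F$ with $A_F\in\mathcal B_F$. Since $\nu(\operatorname{supp}f)=1$, statement $(\mathrm R_r)$ gives $m(\operatorname{supp}f)>0$. ∎

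## 4. Sets of minimal size

A *pattern* in a sort $Y$ is a sequence of $G$-orbits $\tau_n\subseteq Y^n$ such that every length-$j$ subsequence of a tuple in $\tau_n$ lies in $\tau_j$. In other words, it is the type of an indiscernible sequence. Ramsey's theorem and König's lemma give the following extraction principle.

> If a set of finite sequences in $Y$ is closed under subsequences and contains arbitrarily long sequences, then it meets every $\tau_n$ of some pattern $\tau$.

**Lemma 4.1.** *Each sort has only finitely many patterns.*

*Proof.* In a real sort, $\tau$ is determined by $\tau_r$. Any sort is an equivariant image of a real sort. Applying extraction to the lifts of the tuples in a pattern shows that the pattern is the image of a real one. ∎

For infinite $u,v\in R$, write $u\prec v$ if $u\le v^\theta$ for some rational $\theta<1$.

**Lemma 4.2.** *No sort contains infinite definable sets $S_1,S_2,\dots$ with $\mu(S_1)\succ\mu(S_2)\succ\cdots$.*

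*Proof.* Fix a sort $Y$. For each infinite definable $S\subseteq Y$, choose a finite set $B$ over which it is defined. Call $a\in S^n$ *generic* if $\mu(G_Ba)/\mu(S)^n$ is not infinitesimal. Generic tuples exist in every length, and their subsequences are generic. So there is a pattern $\tau$ in which every $\tau_n$ contains a generic tuple from $S$. We say that such a $\tau$ is *attached* to $S$.

Put $d_n=d_n(\tau)=\mu(\tau_{n+1})/\mu(\tau_n)$. For $a\in\tau_n$, this is the measure of
$$X_a=\{x:(a,x)\in\tau_{n+1}\},$$
so $d_n$ is nonincreasing in $n$. If $(a,x)\in\tau_{n+1}$ is generic, then
$$d_n\ge\mu(G_{Ba}x)=\frac{\mu(G_B(a,x))}{\mu(G_Ba)}\ge c_n\,\mu(S)\tag{4.1}$$
for some positive rational $c_n$. In particular $d_n$ is infinite.

Fix $a\in\tau_n$. Apply Lemma 2.2, with $P$ the identity on $X_a$, to the indicator functions of the family $\mathcal F=\{gS\cap X_a:g\in G\}$. This gives $\mu(\mathcal F)\le d_n^{\,s}$ for some $s$. Every $b\in Y^k$ with $(a,b)\in\tau_{n+k}$ lies in $T^k$ for some $T\in\mathcal F$. Hence, for all $k\ge1$,
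$$d_{n+k-1}^{\,k}\le d_n\cdots d_{n+k-1}\le d_n^{\,s}\,\mu(S)^k.\tag{4.2}$$

Call $\tau$ *bad* if it is attached to two sets $S,S'$ with $\mu(S')\prec\mu(S)$. By Lemma 4.1, it suffices to show that no pattern is bad.

Suppose $\tau$ is bad. By (4.1), $\mu(S')\prec d_n$ for every $n$. By (4.2) for $S'$, with $k$ large, for every $n$ there is $n'$ with $d_{n'}\prec d_n$. So the sets $X_a$ include an infinite sequence with $\prec$-decreasing measures. Two of them have a common attached pattern $\tau'$, which is again bad. Applying (4.1) to the larger of the two, we find that
$$\text{there is }n\text{ such that }d_n(\tau)<d_j(\tau')\text{ for all }j .$$
This relation between $\tau$ and $\tau'$ is transitive and irreflexive. Thus the finite nonempty set of bad patterns has a strict partial order with no maximal element, a contradiction. ∎

## 5. Finding strongly minimal sets

**Proposition 5.1.** *Let an open subgroup $H$ act primitively on an infinite definable set $X$. Define $\delta$ using $N=\mu(X)$, and suppose that every infinite definable subset of $X$ has $\delta=1$. Then every definable subset of $X$ is finite or cofinite.*

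### Step 1: distinct points are independent

*We show that $\delta(H\cdot(x_1,\dots,x_m))=m$ whenever $x_1,\dots,x_m\in X$ are distinct.*

Adding one coordinate to a tuple raises the $\delta$ of its orbit by $0$ or $1$. The increase is $0$ exactly when the new point has a finite orbit under the stabiliser of the old tuple.

Consider the relation "$y$ has a finite $H_x$-orbit". It is reflexive and transitive. It is symmetric because it is equivalent to $\delta(H\cdot(x,y))=1$. Its classes are finite, so by primitivity it is equality. This proves the assertion for $m\le2$.

Suppose there is a counterexample, and take a shortest one, $(\bar d,c_1,c_2,c_3)$. Put $H'=H_{\bar d}$ and $c=(c_1,c_2,c_3)$. The $H'$-orbit of each $c_i$ has $\delta=1$. The orbit of each pair of them has $\delta=2$, and so does the orbit of $c$.

Choose $U$ minimal subject to $H'_c\le U\le H'$ and $\delta(H'/U)=0$. For every tuple $a$,
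$$\mu(Ua)\le\mu(H'a)\le\mu(H'/U)\,\mu(Ua),$$
so passing to $U$ preserves these values of $\delta$. Put $Z=Uc$ and $X_i=Uc_i$. By minimality of $U$, every equivariant quotient of $Z$ with more than one point has $\delta>0$. The same follows for each $X_i$.

Let $w$ be the multiple of $1_Z$ that has mean $1$ on $X_1\times X_2\times X_3$. Let $w_{ij}$ be its average over the remaining variable. Since the orbits of pairs have $\delta=2$, each $w_{ij}$ has moderate values. Its average in either variable is $1$. Thus Lemma 2.3 applies to $w_{ij}-1$.

Let $\Gamma=(V,E)$ consist of two cycles of length $2r+2$ sharing one vertex. It has a bipartition $V_1\cup V_2$, we have $|E|=|V|+1$, and any $2r$ vertices induce a forest. Take variables $x_v\in X_i$ for $v\in V_i$, and $z_e\in X_3$ for $e\in E$. For $e=uv$ with $u\in V_1$, write $w_e=w(x_u,x_v,z_e)$. Define
$$f(z)=\mathbb E_x\prod_{e\in E}w_e\qquad(z\in X_3^E).$$
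The fibres of $Z\to X_1\times X_2$ are finite, so
$$\delta(\operatorname{supp}f)\le|V|<|E|=\delta(X_3^E).$$
Thus $\operatorname{supp}f$ has infinitesimal density. We obtain a contradiction by verifying the hypothesis of Lemma 3.1. Write $\approx$ for equality up to a negligible error.

First, if $J\subseteq E$ is a forest and $g$ is a definable function of $(z_e)_{e\in J}$ with $|g|\le1$, then
$$\mathbb E_{x,z}\Bigl[g\prod_{e\in J}w_e\Bigr]\approx\mathbb Eg.\tag{5.1}$$
We use induction on $|J|$. Take an edge $e=uv$ of $J$ with $v$ a leaf, and let $u\in V_i$. Averaging over $x_v$ replaces $w_e$ by $w_{i3}(x_u,z_e)$.

Fix $z_{e'}$ for $e'\ne e$. Let $\alpha(x_u)$ be the average of $\prod_{e'\in J\setminus e}w_{e'}$ over all vertex variables other than $x_u$. Then $\alpha$ has moderate values. Indeed, we can successively average out leaves other than $u$, each time bounding the resulting factor $w_{j3}$ by its maximum.

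Lemma 2.3 now allows us to replace $w_{i3}(x_u,z_e)$ by $1$. The error is uniform in the fixed variables, because definable functions take finitely many values. Averaging $g$ over $z_e$ and using the induction hypothesis proves (5.1).

Now let $g$, with $|g|\le1$, depend on at most $r$ of the $z_e$. Let $W$ be the set of endpoints of these edges, and let $J$ be the forest induced on $W$. Then
$$\mathbb E[fg]=\mathbb E_x\Bigl[\tilde g(x)\prod_{uv\in E\setminus J}w_{12}(x_u,x_v)\Bigr],\qquad\text{where }\ \tilde g=\mathbb E_z\Bigl[g\prod_{e\in J}w_e\Bigr].$$
The function $\tilde g$ depends only on $(x_v)_{v\in W}$. Its values are moderate, since $|\tilde g|\le\prod_{uv\in J}w_{12}(x_u,x_v)$.

If $uv\in E\setminus J$, then $u$ or $v$ lies outside $W$. So no factor other than $w_{12}(x_u,x_v)$ involves both $x_u$ and $x_v$. Fixing the other variables and applying Lemma 2.3, we may replace that factor by $1$. After doing this for every edge outside $J$, we obtain from (5.1) that
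$$\mathbb E[fg]\approx\mathbb E\tilde g\approx\mathbb Eg .$$
This contradicts Lemma 3.1 and completes Step 1.

### Step 2: a moment computation

Suppose that $S\subseteq X$ is definable, infinite and coinfinite. Let $A$ be the $H$-orbit of a real tuple defining $S$, and let $(S_a)_{a\in A}$ be the corresponding conjugates of $S$. Put $p=\mu(S)/N$. By hypothesis $\delta(p(1-p))=0$. Define
$$h(x,a)=1_{S_a}(x)-p,\qquad K(x_1,\dots,x_m)=\mathbb E_a\prod_{i=1}^mh(x_i,a).$$
Then $|K|\le1$, and transitivity gives $K(x,x)=p(1-p)$. Lemma 2.3 applies to $h$. Write its bound as $N^{-2\varepsilon}$. We claim that
$$|K(x_1,\dots,x_m)|\le N^{-\varepsilon}\quad\text{if some entry occurs exactly once.}\tag{5.2}$$
Say that entry is $x_1$. By Step 1, its orbit $O$ under $H_{x_2,\dots,x_m}$ satisfies $\mu(O)\ge N^{1-\varepsilon}$. The function $K(\cdot,x_2,\dots,x_m)$ is constant on $O$. Lemma 2.3, with $\alpha=1_O$ and $\beta=\prod_{i\ge2}h(x_i,\cdot)$, gives $|K|\,\mu(O)/N\le N^{-2\varepsilon}$. This proves (5.2).

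Put $k=r+1$ and $n=2^k$, and choose an even $\ell$ with $\ell\varepsilon\ge n$. For $b=(a_1,\dots,a_\ell)\in B=A^\ell$, put $\Phi(x,b)=\prod_jh(x,a_j)$. Then
$$\mathbb E_b\prod_{i=1}^m\Phi(x_i,b)=K(x_1,\dots,x_m)^\ell .$$
This quantity lies between $0$ and $1$, and it is at most $N^{-n}$ if some entry occurs exactly once. Define
$$T(b_1,\dots,b_k)=\int_X\Phi(x,b_1)\cdots\Phi(x,b_k)\,dx .$$
We estimate three moments of $T$. Below, $C_1,C_2$ denote positive integers.

*Second moment.* Keeping only the diagonal,
$$\mathbb ET^2=\int_{X^2}K^{k\ell}\ge N\bigl(p(1-p)\bigr)^{k\ell}.$$
So $\delta(\mathbb ET^2)\ge1$.

*Fourth moment.* The quadruples in which no entry occurs exactly once have measure at most $3N^2$. Hence
$$\mathbb ET^4=\int_{X^4}K^{k\ell}\le3N^2+1.$$
So $\delta(\mathbb ET^4)\le2$.

*First absolute moment.* Consider the box average
$$\Box=\mathbb E\prod_{\omega\in\{0,1\}^k}T(b_1^{\omega_1},\dots,b_k^{\omega_k})=\int_{X^n}\prod_{i=1}^k\prod_{j=0}^1K\bigl((x_\omega)_{\omega_i=j}\bigr)^\ell ,$$
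where the expectation is over $2k$ independent variables $b_i^j\in B$.

If some point occurs just once or twice among the $x_\omega$, then it occurs exactly once on some facet of the cube. The integrand is then at most $N^{-n}$. All other tuples have at most $n/3$ distinct entries. Therefore $\Box\le C_1N^{n/3}$.

Partition $B^k$ into the finitely many complete types $Q$ over a finite set defining $B$ and $T$. Each $Q$ is defined by a conjunction of atomic and negated atomic formulas, and each such formula involves at most $k-1$ of the blocks $b_i$. Hence $1_Q=u_1\cdots u_k$, where $u_i$ is $\{0,1\}$-valued and does not depend on $b_i$.

Applying Cauchy–Schwarz $k$ times, with the $i$th application removing $u_i$ and doubling $b_i$, gives
$$|\mathbb E[T1_Q]|^{n}\le\Box .$$
Since $T$ is constant on each $Q$,
$$\mathbb E|T|=\sum_Q|\mathbb E[T1_Q]|\le C_2N^{1/3}.$$

Finally, two applications of Cauchy–Schwarz give
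$$(\mathbb ET^2)^3\le(\mathbb E|T|)^2\,\mathbb ET^4 .$$
Applying $\delta$ yields $3\le\frac23+2$, which is false. This proves Proposition 5.1. ∎

## 6. Finite Morley rank

Since $M$ is $\omega$-saturated, Morley rank can be computed using definable sets in $M$. "Rank" now means Morley rank. We use two standard facts, valid in any theory.

**(F1)** If $D$ has finite rank and $\psi$ is a formula, there is a bound on the $n$ for which there exist $a_1,\dots,a_n\in D$ and $c_1,\dots,c_n$ with $\psi(a_i,c_j)\Leftrightarrow i\le j$. Otherwise compactness produces an infinite binary tree of nonempty definable subsets of $D$.

**(F2)** Definable images of sets of finite rank have finite rank. If $X\to Y$ is definable, $Y$ has finite rank, and the fibres have bounded finite rank, then $X$ has finite rank.

For the second part of (F2), suppose the fibres have rank at most $\alpha$, the base has rank $\beta$ and degree one, and the generic fibre has rank $\gamma\in\{-1,\dots,\alpha\}$. Induction on $(\beta,\gamma)$ bounds the rank of $X$ by $(\alpha+1)\beta+\gamma$.

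**Lemma 6.1.** *Every infinite definable set contains an infinite definable subset of finite rank.*

*Proof.* By Lemma 4.2, it contains an infinite definable subset $Y$ whose measure is $\prec$-minimal. Choose an open subgroup $U$ preserving $Y$, and $y\in Y$ with infinite $U$-orbit. Take a maximal chain of subgroups
$$U_y=K_0<K_1<\dots<K_t=U,$$
and let $i$ be least such that $[K_i:K_{i-1}]$ is infinite.

The group $K_i$ acts primitively on $X=K_i/K_{i-1}$. The natural map $K_iy\to X$ has finite fibres of constant size. By the choice of $Y$, every infinite definable subset of $X$ therefore has $\delta=1$, where $N=\mu(X)$. Proposition 5.1 shows that $X$ has rank one. So $K_iy$ has finite rank by (F2). ∎

Let $S(M)$ be the set of $1$-types over $M$, viewed as ultrafilters of definable subsets of $M$. The group $G$ acts on it.

**Lemma 6.2.**

1. *The types of finite rank in $S(M)$ form finitely many $G$-orbits.*
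2. *If $p\in S(M)$ has finite rank, then $G_p$ is open. The unique $G_p$-orbit $S_p\subseteq M$ belonging to $p$ has the same rank as $p$ and has degree one.*

*Proof.* Choose $D\in p$ of the same rank as $p$ and of degree one, defined over a finite set $B$. Then $G_B$ fixes $p$, so $G_p$ is open.

Choose a *Morley sequence* $(a_i)$ in $M$: each $a_{i+1}$ lies in the $G_{Ba_1\dots a_i}$-orbit that belongs to $p$. Subsequences of Morley sequences are Morley sequences, and any two of the same finite length are $G_B$-conjugate. We claim:

> $(*)$ For each formula $\psi(x,y)$ there is $k$ such that every set $\psi(M,c)\in p$ omits fewer than $k$ of the terms $a_i$.

Suppose that such a set omits $k$ terms. Extend those terms to a Morley sequence of length $2k$ whose last $k$ terms satisfy $\psi(x,c)$. Every window of length $k$ is conjugate to $(a_1,\dots,a_k)$. So there are $c_j$ with $\neg\psi(a_i,c_j)\Leftrightarrow i\le j$ for $i,j\le k$. Now (F1) bounds $k$, proving $(*)$.

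(1) By $(*)$ and finiteness of $L$, for all large $n$ an atomic formula with parameters belongs to $p$ if and only if it holds for a majority of $a_1,\dots,a_n$. Suppose two types have Morley sequences with the same pattern. An automorphism matching long initial segments then carries one type to the other, by quantifier elimination. Now apply Lemma 4.1.

(2) Let $\mathcal D=\{gD:g\in G_p\}$, a definable family of members of $p$. Let $D^*$ be the set of points lying in at least half of the members of $\mathcal D$, as measured by $\mu$. It is $G_p$-invariant.

By $(*)$, there is $k$ such that each member of $\mathcal D$ contains more than half of any $2k$ terms $a_i$. By Fubini, one of those terms lies in $D^*$. Hence $D^*$ contains all but finitely many terms, and $(*)$ gives $D^*\in p$. Therefore $S_p\subseteq D^*$.

In each member of $\mathcal D$, the type $p$ is the only type of maximal rank. So it suffices to cover $D^*$ by finitely many members of $\mathcal D$. Suppose this is impossible.

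Choose $x_1,x_2,\ldots\in D^*$ recursively as follows. Whenever $\{x_i:i\in I\}$, for a finite nonempty set $I$, is contained in a member of $\mathcal D$, select one such member $D_I$. Choose all later points outside $D_I$.

By Fubini, some member of $\mathcal D$ contains $n$ of the points $x_1,\dots,x_{2n}$, say those with indices $i_1<\dots<i_n$. Put $I_j=\{i_1,\dots,i_j\}$. Then
$$x_{i_l}\in D_{I_j}\iff l\le j .$$
All these points lie in $D_{I_n}$, a conjugate of $D$. For large $n$ this contradicts (F1). ∎

Note that $gS_p=S_{gp}$ for all $g\in G$.

**Theorem 6.3.** *If $M$ carries a positive measure, then $M$ has finite Morley rank. In particular, $M$ is stable.*

*Proof.* Let $X$ be a $G$-orbit on $M$. Some types containing $X$ have finite rank, for instance the realised ones. By Lemma 6.2(1), we can choose one, $p$, of largest finite rank $\rho$. Its orbit $Gp\cong G/G_p$ is a definable set.

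Suppose $Gp$ is infinite. By Lemma 6.1 it contains an infinite definable set $Q$ of finite rank. By (F2), the set $\bigcup_{q\in Q}S_q\subseteq X$ has finite rank. It belongs to infinitely many types of rank $\rho$, so its rank exceeds $\rho$. This contradicts the choice of $\rho$.

Thus $Gp$ is finite. The set $\bigcup_{q\in Gp}S_q$ has rank $\rho$, and it equals $X$ because it is nonempty and $G$-invariant. Since $M$ is a finite union of orbits, it has finite rank. ∎

## 7. Proofs of the main results

### Proof of Theorem A

(3)⇒(1) is Theorem 6.3.

For (2)⇒(3), embed $M$ elementarily in the ultraproduct $A^*$. Define $\mu(\varphi(M,\bar b))$ to be the nonstandard cardinality of $\varphi(A^*,\bar b)$, an element of an ultrapower of $\mathbb R$. By exactness this depends only on the type of $\bar b$, so $\mu$ is invariant. Since $M$ realises all types over finite sets, every fibre cardinality occurring in $A^*$ already occurs over a point of $M$. The axioms of Definition 2.1 now follow from finite counting.

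(1)⇒(2) is the known direction [AMSW]. A stable homogeneous $L$-structure is the union of a chain of finite homogeneous substructures [La2]. These form an m.e.c., using the partition by quantifier-free types. They eventually satisfy each extension axiom of $M$, so their nonprincipal ultraproducts are elementarily equivalent to $M$. This direction is not used below. ∎

### Limits of regular structures

Let $A_i$ be finite and $i$-regular, with $|A_i|\to\infty$. Let $M$ be a countable elementary substructure of a nonprincipal ultraproduct of the $A_i$.

For quantifier-free $\varphi$, the truth of $\exists x\,\varphi(x,\bar b)$ in the ultraproduct depends only on the quantifier-free type of $\bar b$. So $M$ has quantifier elimination and is homogeneous.

Counting one variable at a time shows that, for quantifier-free $\varphi(\bar x,\bar y)$ and large $i$, the number $|\varphi(A_i,\bar b)|$ depends only on $i$ and the quantifier-free type of $\bar b$. As above, counting defines a positive measure on $M$. By Theorem 6.3, **$M$ has finite Morley rank.**

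### Proof of Corollary C

Finite homogeneous structures are $i$-regular for every $i$. If the corollary failed, we could choose the $A_i$ so that $\varphi$ has the order property in $M$. This contradicts stability. ∎

### Proof of Theorem B

Suppose that for every $i$ there is a finite $i$-regular structure $A_i$ that is not homogeneous. Then $|A_i|>i$, since otherwise regularity would extend every partial isomorphism one point at a time. Form $M$ as above. "Almost all" refers to the ultrafilter.

*Almost all $A_i$ embed in $M$.* We use Shelah's finite cover property theorem [Sh, II.4.4]. Suppose a theory is stable and, in each definable family of equivalence relations, the finite numbers of classes are bounded. Then for each finite set $\Delta$ of formulas there is $k$ such that every $k$-consistent set of instances of $\Delta$ is consistent. This applies to $M$, which is stable and $\omega$-categorical.

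Take $\Delta$ to consist of the atomic and negated atomic formulas in one object variable. A finite structure then embeds in $M$ as soon as all its substructures of size at most $kr+1$ do. Indeed, embed all but one point by induction. By homogeneity, the quantifier-free type of the last point is $k$-consistent, so it is realised.

Almost all $A_i$ satisfy this first-order condition on small substructures. We regard them as substructures of $M$.

*A basis of definable functions.* Let $\mathcal R$ be the ring of definable functions $M\to\mathbb Z$. Each such function has a value at every type. By Lemma 6.2, $1_{S_p}$ equals $1$ at $p$ and vanishes at every other type of rank at least that of $p$. It follows that
$$\{1_{S_p}:p\in S(M)\}$$
is a $\mathbb Z$-basis of $\mathcal R$. For independence, evaluate a relation at a type of largest rank occurring in it. For spanning, subtract the values at the finitely many types of largest rank in the support, and use induction on rank.

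Let $p_1,\dots,p_t$ represent the $G$-orbits on $S(M)$. Choose real tuples $b_j$ with $G_{b_j}\le G_{p_j}$, and quantifier-free formulas $\varphi_j$ with $S_{p_j}=\varphi_j(M,b_j)$. For $A\subseteq M$, let $\mathcal R_A$ be the span of the indicators of the sets
$$S_{gp_j}=\varphi_j(M,gb_j)\qquad\text{with }gb_j\text{ a tuple from }A .$$

*For almost all $A=A_i$, the group $\mathcal R_A$ contains the indicator of every $A$-definable subset of $M$.* Put $s=\max(r,2|b_1|,\dots,2|b_t|)$. Up to the action of $G$, there are finitely many pairs $(a,D)$ with $|a|\le s$ and $D\subseteq M$ definable over $a$. The tuples $gb_j$ needed to expand $1_D$ in the basis therefore form a tuple $c$ of bounded length.

Almost all $A_i$ satisfy the extension axioms of $M$ for tuples $(a,c)$ of this length. So if $a$ lies in $A$, some element of $G_a$ moves $c$ into $A$. That element fixes $D$, and hence $1_D\in\mathcal R_A$.

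By the choice of $s$, it follows that $\mathcal R_A$ is closed under multiplication. It also contains $1$ and the indicators of atomic formulas over $A$. The assertion now follows from quantifier elimination.

*Counting is invariant.* Fix such an $A=A_i$ with $i$ large. By regularity, the number $n_j=|\varphi_j(A,b)|$ is the same for all tuples $b$ from $A$ with the type of $b_j$. Define a linear map $\Lambda:\mathcal R\to\mathbb Z$ on the basis by
$$\Lambda(1_{S_{gp_j}})=n_j .$$
It is $G$-invariant, and on $\mathcal R_A$ it agrees with summation over $A$. Hence $|D\cap A|=\Lambda(1_D)$ for every $A$-definable $D\subseteq M$.

Let $a,a'$ be tuples from $A$, of any length, with the same quantifier-free type. They are $G$-conjugate. So for every quantifier-free $\varphi(x,\bar y)$,
$$|\varphi(A,a)|=\Lambda(1_{\varphi(M,a)})=\Lambda(1_{\varphi(M,a')})=|\varphi(A,a')| .$$
Every partial isomorphism of $A$ therefore extends to any further point, and hence to an automorphism. This contradicts the choice of $A_i$. ∎
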